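\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{teo}{Theorem}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{pro}[teo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\bS}{\mathbb S}
\newcommand{\bE}{\mathbb E}
\newcommand{\bT}{\mathbf T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\dG}{\mathrm d\Gamma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Vanishing compressibility of the Laughlin phase]{Vanishing compressibility of the Laughlin phase\\ at every odd denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider electrons in the lowest Landau level on a sphere with $Q$ flux quanta, interacting through the Haldane pseudopotential of the Laughlin state at filling $1/\ell$. For every odd $\ell\geq3$ and every $\kappa>0$ we prove that a deficit of $n$ flux quanta costs an energy between $c\,n(n/Q)^\kappa$ and $Cn$. The energy density at filling $1/\ell+\eps$ is therefore $\eps^{1+o(1)}$, and the compressibility vanishes to all orders in the chemical potential. A local version bounds the density of arbitrary states in terms of their energy. No spectral gap and no screening property of the Laughlin plasma is assumed.
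\end{abstract}

\maketitle

\section{The Laughlin phase and its parent Hamiltonian}

Laughlin's theory \cite{Lau} of the fractional quantum Hall effect assigns an incompressible state to each filling factor $1/\ell$. We fix an odd $\ell\geq3$ and use Haldane's spherical geometry \cite{Hal} with $Q\geq\ell$ flux quanta. Let $\bS$ be the sphere of radius $\sqrt Q/2$. Its points are represented by unit spinors $z=(X,Y)$, so that the chordal distance is $|z-z'|=\sqrt Q\,|XY'-YX'|$. Integrals and areas refer to the invariant measure $dz$ of total mass $Q+1$.

The lowest Landau level is the space $V_Q$ of homogeneous polynomials of degree $Q$ in $X,Y$, with the $L^2(dz)$ norm. Each point $z$ is the center of an orthonormal basis $e_m(z)$, $0\leq m\leq Q$, which for $z=(1,0)$ is $\binom Qm^{1/2}X^{Q-m}Y^m$. We write $c_m(z)$ for the corresponding fermionic annihilation operators and $N_m(z)=c_m(z)^*c_m(z)$. The density of a state is $\rho(z)=\langle N_0(z)\rangle$.

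The parent Hamiltonian \cite{Hal,TK} on $\bigwedge^NV_Q$ is
\begin{equation}
H=\sum_{i<j}\ \sum_{m<\ell}P^{(m)}_{ij},
\end{equation}
where $P^{(m)}$ projects a pair onto relative angular momentum $m$, that is, total spin $Q-m$. Its kernel is the Laughlin phase: it consists of the multiples of $\prod_{i<j}(X_iY_j-Y_iX_j)^\ell$. The kernel is trivial precisely when the \emph{flux deficit}
\[
n=\ell(N-1)-Q
\]
is positive. We denote the lowest eigenvalue of $H$ by $E(N,Q)$.

We shall use the local energy
\begin{equation}
W(z)=\sum_{m=1}^{\ell-1}N_0(z)N_m(z),\qquad W_D=\int_DW(z)\,dz,\qquad W=W_{\bS}.
\end{equation}
By rotation invariance $W$ is a combination of the pair projections. The pair $e_0\wedge e_j$ has components only in the channels $m\leq j$. For odd $j$ its component in the channel $m=j$ is nonzero and has a nonzero limit as $Q\to\infty$. Hence $cH\leq W\leq CH$, with constants that depend only on $\ell$.

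Lieb, Rougerie and Yngvason \cite{LRY1} distinguish two aspects of incompressibility. One is that the density cannot exceed $1/\ell$ \emph{within} the Laughlin phase, which they prove. The other is that leaving this phase is expensive, which they assume in the form of a spectral gap. The two together are meant to explain why a weak pressure or a weak potential does not compress the system. Here we prove a form of this conclusion directly, for all odd $\ell$ and without the gap assumption.

\section{Compression estimates}

For functions in the planar Laughlin phase, the optimal density bound was proved in \cite{LRY1,LRY2}, after earlier work in \cite{RY}. Thoma \cite{Tho} extended it to large microscopic scales. These results say nothing about states of positive energy.

The spectral gap, conjectured in the form stated in \cite{Rou}, was first obtained for truncated models in thin geometries \cite{NWY}. For $\ell=3$ on the sphere it has recently been proved by OpenAI \cite{OAI} and by Scheer and Khalaf \cite{SK}; see also \cite{Gao}, and \cite{LNWY} for the relation between neutral and charge gaps. These proofs rest on finite computations specific to $\ell=3$. One should not expect a gap for all $\ell$, since simulations \cite{CLWH} indicate that the Laughlin state is a crystal for $\ell\gtrsim70$.

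Closest to our subject is the work of Liang and Yao \cite{LY}. For the minimal $p$-body contact interactions they show, by counting degrees in a fixed window, that the energy density is positive at any fixed excess filling $\eps$. Positivity does not decide the compressibility, because an ordinary compressible fluid also has a positive energy density, of order $\eps^2$. What matters is the exponent, and our main result determines it.

\begin{teo}[\textbf{Energy of compression}]\label{thm:main}\mbox{}\\
Let $\ell\geq3$ be odd and $\kappa>0$. There are $c=c(\ell,\kappa)>0$ and $C=C(\ell)$ such that, for all $Q\geq\ell$ and $N\leq Q+1$ with $n\geq1$,
\begin{equation}
c\,n\Big(\frac nQ\Big)^{\kappa}\leq E(N,Q)\leq Cn .
\end{equation}
\end{teo}

In particular, one missing flux quantum costs $Q^{-o(1)}$. In the thermodynamic limit, the energy per flux quantum at filling $1/\ell+\eps$ lies between $c\eps^{1+\kappa}$ and $C\eps$.

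\begin{cor}[\textbf{Vanishing compressibility}]\label{cor:mu}\mbox{}\\
For every $k\geq1$ there is $C_k$ such that, for all $\mu>0$, any $N$ minimizing $E(N,Q)-\mu N$ satisfies
\[
\Big|\frac NQ-\frac1\ell\Big|\leq C_k\,\mu^k+\frac CQ .
\]
\end{cor}

The estimate also holds locally. In this form it extends the density bound of \cite{LRY1} to arbitrary states.

\begin{teo}[\textbf{Local bound}]\label{thm:local}\mbox{}\\
For every $\kappa>0$ there are $c,\alpha>0$ such that, for every $Q$, every $N$-particle state and every cap $D\subset\bS$,
\begin{equation}
\eps:=\frac1{|D|}\int_D\rho-\frac1\ell\ \geq\ |D|^{-\alpha}\qquad\Longrightarrow\qquad\langle W_D\rangle\geq c\,|D|\,\eps^{1+\kappa}.
\end{equation}
\end{teo}

For an external potential $V$, let $E^{\rm bt}_V$ be the minimum of $\int V\rho$ over $0\leq\rho\leq1/\ell$ with $\int\rho=N$. In \cite{LRY1} this ``bathtub energy'' is shown to be an asymptotic lower bound within the Laughlin phase. The restriction to that phase can now be lifted, at a price that is small to all orders.

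\begin{cor}[\textbf{Weak external potentials}]\label{cor:pot}\mbox{}\\
Let $V$ be the dilation to $\bS$ of a fixed continuous function on the unit sphere, and $v=\max V-\min V$. For $N\leq(Q+1)/\ell$ and every $k\geq2$, as $Q\to\infty$,
\[
H+\sum_{i=1}^NV(z_i)\ \geq\ E^{\rm bt}_V-C_k\,v^k\,Q-o(Q)\qquad\text{on }\textstyle\bigwedge^NV_Q .
\]
\end{cor}

The results have limits. We do not reach $\kappa=0$, so a charge gap that is uniform in $Q$ is not proved. Neutral excitations and bosons are not treated. For $\ell=3$ a linear lower bound is known from the gap results (see the discussion in \cite{LY}), so the new cases are $\ell\geq5$.

\section{Proof strategy: Read's operator and a weak measurement}

All the statements above are deduced in Appendix~\ref{app:B} from one inequality on Fock space, in which $\hat N$ is the number operator.

\begin{pro}\label{pro}
For every $\kappa>0$ there is $c>0$ such that $W\geq c\,Q^{-\kappa}(\ell\hat N-\ell-Q)$ for all $Q\geq\ell$.
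\end{pro}

In this section we derive it from four lemmas, which are proved in Appendix~\ref{app:A}.

We write $\lesssim$ for inequalities up to constants depending on $\ell$ only, and $Q^{-\infty}$ for quantities that decay faster than every power of $Q$. For a one-body operator $O$, $\Gamma(O)$ is its tensor power and $\dG(O)$ its sum over the particles. With $\Pi_z$ the projection onto $e_0(z)$, the Toeplitz operator of a function $g$ is $T(g)=\int g(z)\Pi_z\,dz$. Thus $T(1)=1$. For real $g$ set
\begin{equation}
\cN(O)=\dG(O)-\frac{\tr O}\ell,\qquad A_g=T(e^{g/2}),\qquad P_g=\frac{\Gamma(A_g)}{(\det A_g)^{1/\ell}} .
\end{equation}
One may think of $P_g^2$ as $\exp\int g\,(\rho-1/\ell)$.

The starting point is Read's composite boson operator \cite{Read} (see also \cite{GM,RS}), which removes an electron together with $\ell$ flux quanta. Let $U_a:V_{Q-\ell}\to V_Q$ be multiplication by $(\sqrt Q(X_aY-Y_aX))^\ell$, where both spaces carry the $L^2(dz)$ norm. Put
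\[
U_a^-=(U_a^*U_a)^{-1}U_a^*,\qquad S_{ab}=U_aU_b^- .
\]
For $\Psi\in\bigwedge^NV_Q$, the vector $\Gamma(U_a^-)c_0(a)\Psi$ is homogeneous of degree $-n$ in $a$. It fails to be holomorphic only where $\Psi$ has energy. A section of negative degree is determined by its $\bar\partial$-derivative, and this gives the first lemma.

\begin{lem}[\textbf{Cauchy formula}]\label{lem:cauchy}\mbox{}\\
Let $\Psi\in\bigwedge^NV_Q$ be normalized, with $n\geq1$. There are vectors $r(a)$ and $r(a,b)$ with
\[
\|r(a)\|\leq\langle W(a)\rangle^{1/2},\qquad\|r(a,b)\|\lesssim\frac{\langle W(b)\rangle^{1/2}}{|a-b|},
\]
such that, for all $\Phi$ and all $f\in V_{n-1}$ with $f(a)\neq0$,
\[
\langle\Phi,c_0(a)\Psi\rangle=\langle\Phi,r(a)\rangle+\int\frac{f(b)}{f(a)}\,\big\langle\Gamma(S_{ab}^*)\Phi,r(a,b)\big\rangle\,db .
\]
\end{lem}

To use this formula we need an electron near $a$. Define
\begin{equation}
s=(\log Q)^{3/5},\qquad m_1=\lceil(\log Q)^{4/5}\rceil,
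\end{equation}
and decompose according to the first occupied orbital:
\begin{equation}\label{first}
1=\sum_{j<m_1}c_j(a)^*O_j(a)+\Omega_a,\qquad O_j=c_j\prod_{i<j}(1-N_i),\qquad\Omega_a=\prod_{i<m_1}(1-N_i(a)).
\end{equation}
The next lemma compares $\Gamma(S^*_{ab})$ with the exponential of the potential difference that the excess charge creates between $b$ and $a$. Its point is that no power of $|a-b|$ is lost.

\begin{lem}[\textbf{The weight}]\label{lem:weight}\mbox{}\\
There is a regularization $h=h_{ab}$ of $\gamma=\ell\log|z-b|^2-\ell\log|z-a|^2$, given by \eqref{h}, such that for $|a_0-a|\leq1$, $j<m_1$ and every vector $\chi$,
\[
\|\Gamma(S_{ab}^*)O_j(a_0)\chi\|\leq Q^{o(1)}\|P_h^{-1}\chi\| .
\]
\end{lem}

The weight $P_h^{-1}$ can be exponentially large, so we want to choose $a$ and $f$ according to where the excess charge sits. Measuring the particle positions would be too crude, since the cyclotron motion adds a noise of variance $\log Q$ to the potential. We use instead a weak measurement of the projected density. Its slow modes nearly commute wherever the density is nearly constant \cite{GMP}.

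For a function $\vartheta$, which will be the measured excess density, and a constant $\Lambda$, put
\begin{equation}
u(b)=-\ell\int\log|z-b|^2\,\vartheta(z)\,dz,\qquad\omega_{ab}=\exp\Big(u(b)-u(a)-\Lambda\int(w_a+w_b)\vartheta\Big).
\end{equation}
Here and below
\[
w_a(z)=\frac1{s+|z-a|^2},\qquad\psi_a(z)=\Big(\log\frac{m_1}{100\,|z-a|^2}\Big)_+ .
\]

\begin{lem}[\textbf{Measuring the excess charge}]\label{lem:meas}\mbox{}\\
There is $C_0=C_0(\ell)$, and for every $\eta>0$ there is $\Lambda>0$, such that the following holds for large $Q$. Let $0\leq\mu\leq1/\log Q$, and let $\Psi\in\bigwedge^NV_Q$ be a normalized ground state of $W-\mu\ell\hat N$ on Fock space. Then there is a normalized positive-operator-valued measure $F$ on $\bigwedge^NV_Q$ whose outcomes are smooth real functions $\vartheta$ with $\int\vartheta=(n+\ell-1)/\ell$. Writing $F(\zeta)=\int\zeta\,dF$ and $\bE[\zeta]=\langle\Psi,F(\zeta)\Psi\rangle$, we have:
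\begin{enumerate}
\item[(a)] $\|\vartheta\|_\infty\leq C_0$ with probability at least $1/2$.
\item[(b)] For all $a,b$ and all bounded $\zeta=\zeta(\vartheta)$,
\[
\|P_{h_{ab}}^{-1}F(\zeta)\Psi\|^2\leq Q^\eta\,\bE\big[|\zeta|^2\omega_{ab}\big]+Q^{-\infty}\sup|\zeta|^2\omega_{ab}.
\]
\item[(c)] If $|\zeta|\lesssim1$, and $\zeta=0$ unless $\int\psi_a\vartheta\geq-1$, then $\|\Omega_aF(\zeta)\Psi\|\leq Q^{-\infty}$.
\end{enumerate}
\end{lem}

Once $\vartheta$ is known, the choice of $a$ and $f$ is a classical problem. It is solved by the Bergman kernel of $V_{n-1}$ with weight $e^u$. The factor $n$ in Theorem~\ref{thm:main} is the dimension of this space.

\begin{lem}[\textbf{Choice of test points}]\label{lem:berg}\mbox{}\\
Fix $\Lambda>0$. Let $1\leq n\leq\ell Q$, $\|\vartheta\|_\infty\leq C_0$ and $\int\vartheta=(n+\ell-1)/\ell$. There are a radius $r_0=r_0(\ell)\in(0,1]$, a function $\nu$ with $0\leq\nu\lesssim1$ and $n/2\leq\int\nu\leq n$, and polynomials $f_a\in V_{n-1}$, all measurable in $(\vartheta,a)$, with the following properties. If $\nu(a)>0$ and $|a'-a|=r_0$, then $\int\psi_a\vartheta\geq-1$, $f_a(a')\neq0$, and
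\[
G(b)=\nu(a)\,\Big|\frac{f_a(b)}{f_a(a')}\Big|^2\omega_{a'b}\qquad\text{satisfies}\qquad\sup G+\int G\leq Q^{o(1)} .
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{pro}]
For each fixed $Q$, $W$ is strictly positive in the sectors with $n\geq1$. We may therefore take $Q$ large. Put $\mu=Q^{-\kappa}$ and suppose that $W-\mu(\ell\hat N-\ell-Q)$ has a negative eigenvalue. Take a ground state $\Psi$ with definite particle number. Then $n\geq1$ and $E:=\langle W\rangle<\mu n$.

Apply Lemma~\ref{lem:meas} with $\eta=\kappa/2$. Take $\nu$ from Lemma~\ref{lem:berg} if $\|\vartheta\|_\infty\leq C_0$, and $\nu=0$ otherwise. The vectors $\chi_a=F(\nu(a))\Psi$ satisfy
\[
\int\langle\chi_a,\Psi\rangle\,da\geq\frac n4,\qquad\int\|\chi_a\|^2da\leq\bE\int\nu^2\lesssim n,\qquad\|\Omega_a\chi_a\|\leq Q^{-\infty}.
\]
On the circle $|a'-a|=r_0$, parametrized by an angle $t$, we have up to a phase
\[
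c_0(a')=\sum_m\binom Qm^{1/2}\Big(1-\frac{r_0^2}Q\Big)^{(Q-m)/2}\Big(\frac{r_0}{\sqrt Q}\Big)^me^{imt}c_m(a).
\]
For $j<m_1$, therefore, $c_j(a)$ is an average of the $c_0(a')$ with coefficients bounded by $e^{Cm_1\log m_1}=Q^{o(1)}$. Let $\int d(a,a')$ denote integration over $a$ and averaging over this circle. By \eqref{first}, there is a $j<m_1$ with
\begin{equation}\label{step}
n\leq Q^{o(1)}\int\big|\langle O_j(a)\chi_a,c_0(a')\Psi\rangle\big|\,d(a,a').
\end{equation}

Use Lemma~\ref{lem:cauchy} at the point $a'$ with $\Phi=\nu(a)O_j(a)F(d\vartheta)\Psi$ and $f=f_a$, and integrate over $\vartheta$. Set $\zeta=\nu(a)\overline{f_a(b)/f_a(a')}$. By Lemma~\ref{lem:weight}, the integrand in \eqref{step} is at most
\[
\|\chi_a\|\langle W(a')\rangle^{1/2}+Q^{o(1)}\int\|P_{h_{a'b}}^{-1}F(\zeta)\Psi\|\,\frac{\langle W(b)\rangle^{1/2}}{|a'-b|}\,db .
\]
The first term contributes $O(\sqrt{nE})$. For the second, write $\varrho=|a'-b|$. Since $|\zeta|^2\omega_{a'b}=\nu(a)G(b)$, Lemmas~\ref{lem:meas}(b) and~\ref{lem:berg} give the first of the two bounds
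\[
\iint\frac{1+\varrho}\varrho\|P_{h_{a'b}}^{-1}F(\zeta)\Psi\|^2db\,d(a,a')\leq Q^{\eta+o(1)}n,\qquad\iint\frac{\langle W(b)\rangle}{\varrho(1+\varrho)}\,db\,d(a,a')\lesssim E\log Q .
\]
By the Cauchy--Schwarz inequality, $n\leq Q^{\eta/2+o(1)}\sqrt{nE}$. This means $E\geq Q^{-\kappa/2-o(1)}n$, which contradicts $E<Q^{-\kappa}n$.
\end{proof}

\section{Conclusion}

For every odd $\ell$, compressing the Laughlin phase costs an energy that is linear in the excess charge, up to a factor that is smaller than any power. The compressibility thus vanishes, and the bathtub bound holds to all orders in a weak potential. This does not depend on whether the Laughlin state is a liquid or a crystal. The inputs are the analytic structure of the lowest Landau level, the homogeneity of the magnetic field and the Pauli principle. Whether $\kappa=0$ is allowed for all $\ell$ remains open.

\appendix
\section{Proofs of the main lemmas}\label{app:A}

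\subsection{A kernel calculus}

The tail bound for the binomial distribution gives
\begin{equation}\label{gauss}
|\langle e_0(z'),e_m(z)\rangle|\leq e^{-(|z-z'|-\sqrt m)^2/2}.
\end{equation}
Because the particles are fermions,
\begin{equation}\label{pauli}
\|\cN(O)\|\leq2\|O\|_1,\qquad\|\Gamma(J+O)\|\leq e^{\|O\|_1}\quad\text{if }\|J\|\leq1 .
\end{equation}

A \emph{weight} is a function $\sigma\geq0$ with $\sigma(z)\leq Ce^{C|z-z'|}\sigma(z')$. Put $O(z,z')=\langle e_0(z),Oe_0(z')\rangle$, and write
\[
O\prec\sigma\qquad\text{if}\qquad|O(z,z')|\lesssim\sigma(z)e^{-\theta|z-z'|}.
\]
Here $\theta$ is a large constant. By \eqref{gauss} it can initially be taken as large as we wish, and it is reduced by a fixed factor in each of finitely many steps. We say that a function $g$ has \emph{oscillation} $\tau$ if for each $z$ there is a number $g_z$ with $\int|g(z')-g_z|^2e^{-C|z-z'|}dz'\lesssim\tau(z)^2$. By Poincar\'e's inequality, every $f$ has oscillation
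\[
\tau_f(z)=\Big(\int|\nabla f(z')|^2e^{-|z-z'|}dz'\Big)^{1/2},\qquad\text{and}\qquad\|\tau_f\|_2\lesssim\|\nabla f\|_2 .
\]
Let $D_1,D_2,D_3$ be the angular momenta divided by $\sqrt Q$. They are $(Q+2)/Q$ times the Toeplitz operators of the Cartesian coordinates. Moreover $[D_i,T(g)]=T(\partial_ig)$, where the $\partial_i$ are rotation generators with $\sum_i|\partial_ig|^2\asymp|\nabla g|^2$. We use four rules.

\smallskip\noindent\textbf{(K1)} If $O_i\prec\sigma_i$, then $O_1O_2\prec\sigma_1\sigma_2$ and $\|O_i\|_1\lesssim\int\sigma_i$. If $r\prec\sigma$ and $\sup\sigma$ is small, then $(1+r)^{-1}-1\prec\sigma$.

These follow by composing kernels and summing the Neumann series.

\smallskip\noindent\textbf{(K2)} If $g_i$ has oscillation $\tau_i$ and $O\prec\sigma$, then
\[
[T(g_1),O]\prec\tau_1\sigma,\qquad T(g_1)T(g_2)-T(g_1g_2)\prec\tau_1\tau_2 .
\]
Indeed, both expressions are unchanged when constants are subtracted from $g_1$ and $g_2$. To estimate the kernel at $(z,z')$, subtract $(g_i)_z$.

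\smallskip\noindent\textbf{(K3)} If $[D_i,O]\prec\sigma$ for all $i$, then $o(z)=O(z,z)$ satisfies $|\nabla o|\lesssim\sigma$ and $O-T(o)\prec\sigma$.

The first claim is rotation covariance. For the second, write $O-T(o)=\int(1-\Pi_z)O\Pi_z\,dz$. A bounded linear combination $b_z$ of the $D_i$ maps $e_m(z)$ to $(m(Q-m+1)/Q)^{1/2}e_{m-1}(z)$. For $m\geq1$ this factor is at least one, so
\[
|\langle e_m(z),Oe_0(z)\rangle|\leq|\langle e_{m-1}(z),[b_z,O]e_0(z)\rangle|\lesssim\sigma(z)e^{-\theta\sqrt m/2}.
\]
Now sum over $m\geq1$, using \eqref{gauss}.

\smallskip\noindent\textbf{(K4)} Let $f\mapsto O(f)$ be linear on a Hilbert space with orthonormal basis $(f_\alpha)$. Suppose that $O(f)\prec\sigma\tau^f$, where $\|\tau^f\|_2\leq L\|f\|$. Then
\[
\sum_\alpha\cN(O(f_\alpha))^*\cN(O(f_\alpha))\lesssim L^2\int\sigma^2 .
\]
To see this, note that $\cN(O)=\iint O(z,z')\,\cN(|e_0(z)\rangle\langle e_0(z')|)\,dz\,dz'$. For a unit vector $\Phi$, the map $f\mapsto\cN(O(f))\Phi$ is therefore a composition of two maps. The first is $f\mapsto O(f)(z,z')e^{|z-z'|}/\sigma(z)\in L^2(\bS\times\bS)$, of norm $\lesssim L$. The second has squared Hilbert--Schmidt norm $\lesssim\int\sigma^2$.

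\smallskip
Fix a small $\eps_0>0$. A real function $g=k+\varphi$ is \emph{admissible} if
\[
|\nabla k|^2+|\nabla^2k|\leq\sigma^2,\qquad|\varphi|\leq\lambda1_D,
\]
for a weight $\sigma\leq\eps_0$, a cap $D$ with $|D|\geq1$, and $\lambda\in\{0\}\cup[1/s,\eps_0]$. We then put
\[
\bar\sigma=\sigma+\lambda e^{-\dist(\cdot,D)},\qquad\cE=1+\int\bar\sigma^2 .
\]
By (K2), $A_gA_{-g}-1\prec\bar\sigma^2$, and so $A_g^{\pm1}\prec e^{\pm k/2}$. More generally, a product of at most three factors $A_{g_i}^{\pm1}$ equals $(1+r)A_{\sum\pm g_i}$ with $r\prec\bar\sigma^2$ and $\|r\|\leq1/2$. Hence, by \eqref{pauli},
\begin{equation}\label{compose}
e^{-C\cE}\|P_{\sum\pm g_i}\Phi\|\leq\Big\|\prod_iP_{g_i}^{\pm1}\,\Phi\Big\|\leq e^{C\cE}\|P_{\sum\pm g_i}\Phi\| .
\end{equation}

We also use the standard \emph{loss channel} of a contraction $J$ between one-body spaces. Given an even state, there is another state whose normal-ordered correlations are those of the first with each $c(e)$ replaced by $c(Je)$. It is obtained by extending $J$ to an isometry and putting the added modes in the vacuum.

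\subsection{Proof of Lemma~\ref{lem:cauchy}}

Let $\pi_a=1-U_aU_a^-$, the projection onto the orbitals $e_m(a)$ with $m<\ell$. Put
\[
\xi(a)=\Gamma(U_a^-)c_0(a)\Psi,\qquad r(a)=c_0(a)\Psi-\Gamma(U_a)\xi(a)=(1-\Gamma(1-\pi_a))c_0(a)\Psi .
\]
Since $1-\Gamma(1-\pi_a)\leq\dG(\pi_a)$, we have $\|r(a)\|^2\leq\langle W(a)\rangle$.

As functions of the spinor $b$, $c_0(b)\Psi$ and $U_b$ are holomorphic, of degrees $Q$ and $\ell$. So $\xi$ has degree $Q-\ell(N-1)=-n$. Differentiating in a local coordinate of unit length gives
\[
\bar\partial U_b^-=(U_b^*U_b)^{-1}(\partial U_b)^*\pi_b .
\]
The operator $\partial U_b$ raises the orbital index by $\ell-1$. Hence $\bar\partial U_b^-$ is a bounded multiple of $|e'\rangle\langle e_{\ell-1}(b)|$, where $e'$ is the lowest orbital of $V_{Q-\ell}$ at $b$. Thus $\bar\partial\xi(b)$ is a bounded multiple of
\[
c(e')^*\,\Gamma(U_b^-)\,c_{\ell-1}(b)c_0(b)\Psi=\Gamma(U_b^-)\,c(U_be')^*\,c_{\ell-1}(b)c_0(b)\Psi .
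\]
In other words $\bar\partial\xi(b)=\Gamma(U_b^-)r'(b)$ with $\|r'(b)\|\lesssim\langle W(b)\rangle^{1/2}$.

The section $f\xi$ has degree $-1$. In the stereographic chart centered at $a$ it decays at infinity, so the Cauchy--Pompeiu formula has no boundary term. It reads
\[
f(a)\xi(a)=\int\mathcal C(a,b)f(b)\bar\partial\xi(b)\,db,\qquad|\mathcal C(a,b)|\lesssim|a-b|^{-1}.
\]
Apply $\Gamma(U_a)$ and take $r(a,b)=\mathcal C(a,b)r'(b)$.\qed

\subsection{Proof of Lemma~\ref{lem:weight}}

Put $R=1+|a-b|$ and $d(z)=1+\dist(z,\{a,b\})$. Consider
\[
G=S_{ab}S_{ab}^*+R^{-2\ell}\pi_a=U_a(U_b^*U_b)^{-1}U_a^*+R^{-2\ell}\pi_a .
\]
The two summands act on complementary subspaces, and $\det U_a^*U_a=\det U_b^*U_b$ by symmetry. Therefore
\begin{equation}\label{det}
\det G=R^{-2\ell^2},\qquad G^{-1}=S_{ba}^*S_{ba}+R^{2\ell}\pi_a .
\end{equation}

Let $\beta_0$ be a smooth radial probability kernel of large fixed radius, and $h_0=\beta_0*\gamma$. By Newton's theorem $h_0=\gamma$ outside bounded neighborhoods of $a$ and $b$. Everywhere,
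\begin{equation}\label{size}
e^{h_0/2}\asymp\Big(\frac{1+|z-b|}{1+|z-a|}\Big)^\ell .
\end{equation}
The operator $S_{ab}$ is $1-\pi_b$ followed by multiplication with a rational function $\phi$, where $|\phi|^2=e^{-\gamma}$. Let $\tilde\phi$ be $\phi$ with its pole cut off smoothly at distance one. Then $|\nabla^i\tilde\phi|\lesssim e^{-h_0/2}d^{-i}$ for $i\leq2$. By \eqref{gauss} and Cauchy's estimates near $b$,
\[
S_{ab}-T(\tilde\phi)\prec e^{-h_0/2}e^{-|z-b|}.
\]
Also $R^{-2\ell}\pi_a\prec e^{-h_0}e^{-|z-a|}$. Rule (K2) and the Leibniz rule now give
\[
A_{h_0}GA_{h_0}=1+r,\qquad r\prec d^{-2},\qquad[D_i,r]\prec d^{-3}.
\]

Let $h_1$ be $-r(z,z)$, cut off smoothly in large fixed neighborhoods of $a$ and $b$. We define
\begin{equation}\label{h}
h=\beta_0*\gamma+h_1,\qquad\text{where}\qquad|h_1|+|\nabla^2h_1|\lesssim d^{-2},\quad|\nabla h_1|\lesssim d^{-3}.
\end{equation}
If the two fixed radii are large enough, $h$ is admissible with $\sigma=\min(\eps_0,C/d)$, and then $\cE\lesssim\log Q$.

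By (K2), $A_hA_{h_0}^{-1}-1-\frac12T(h_1)\prec d^{-3}$. By (K3), $r+T(h_1)\prec d^{-3}$. So $A_hGA_h=1+r'$ with $r'\prec d^{-3}$, and hence $\|r'\|_1\lesssim1$. The second formula in \eqref{det} gives $G^{-1}\prec e^h$, so $(1+r')^{-1}$ is bounded too. It follows that $\Gamma(1+r')\lesssim1$ and $\det(1+r')\asymp1$. With the first formula in \eqref{det}, we obtain on Fock space
\begin{equation}\label{wbound}
\Gamma(S_{ab}S_{ab}^*)\leq\Gamma(G)\lesssim\Gamma(A_h)^{-2}\asymp R^{-2\ell}P_h^{-2}.
\end{equation}

Finally, $P_h^{-1}c(e)P_h=c(A_he)$ and $P_h^{-1}c(e)^*P_h=c(A_h^{-1}e)^*$. For $i<m_1$, \eqref{gauss} and \eqref{size} give $\|A_h^{\pm1}e_i(a_0)\|\lesssim R^{\pm\ell}m_1^C$. The operator $O_j$ is a product of $j+1$ annihilation and $j$ creation operators. Hence
\[
\|P_h^{-1}O_j(a_0)P_h\|\leq R^\ell e^{Cm_1\log m_1}=R^\ell Q^{o(1)}.
\]
The power of $R$ cancels against the one in \eqref{wbound}.\qed

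\subsection{The ground state has no large dense regions}

Partition $\bS$ into cells $I$ with area between $M$ and $CM$, and with diameter and perimeter $\lesssim\sqrt M$.

\begin{lem}\label{lem:dense}
Let $\delta>0$. If $\lambda$ is small and $M$ is large, both depending on $\delta$, the following holds for large $Q$ and $\Psi$ as in Lemma~\ref{lem:meas}. For every cap $D$ with $|D|\geq Q^\delta$ and every union of cells $\Sigma\subset D$, the function $\varphi=\lambda1_\Sigma$ satisfies
\[
\|P_\varphi\Psi\|^2\leq e^{\lambda\delta|D|/2}.
\]
\end{lem}

\begin{proof}
We begin with a degree count in a fixed window, in the spirit of \cite{LY}. Fix $m_0$. We claim that, for distinct $j_1,\dots,j_k<m_0$,
\begin{equation}\label{degree}
\sum_ij_i<\ell\binom k2\quad\Longrightarrow\quad N_{j_1}(z)\cdots N_{j_k}(z)\leq C(m_0)\,W_{B(z,1)} .
\end{equation}
Take $z=(1,0)$ and use the coordinate $t=\sqrt Q\,Y/X$. Annihilating $k$ particles turns a vector $\Phi$ into an antisymmetric polynomial $\Phi(t_1,\dots,t_k)$ with coefficients in Fock space. For $i<\ell$, Cauchy's estimates and $\|c_m\|\leq1$ bound the Taylor coefficients of $\partial_{t_2}^i\Phi|_{t_2=t_1}$, up to any fixed order, by $C\langle\Phi,W_{B(z,1)}\Phi\rangle^{1/2}$. An antisymmetric homogeneous polynomial on which all these restrictions vanish is divisible by $\prod_{i<j}(t_i-t_j)^\ell$. It is therefore zero if its degree is less than $\ell\binom k2$. Equivalence of norms in finite dimension gives \eqref{degree}.

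On occupation patterns that contain no family as in \eqref{degree},
\[
\sum_m(m_0-m)_+N_m\leq\max_k\Big(km_0-\ell\binom k2\Big)\leq\frac{(m_0+\ell/2)^2}{2\ell}.
\]
Let $K_z$ be the one-body operator with eigenvalues proportional to $(m_0-m)_+$ in the basis $e_m(z)$, normalized to trace one. We have shown that $\cN(K_z)\leq C/m_0+C(m_0)W_{B(z,1)}$. Since $\int K_z\,dz=1$, the operator $\int_\Sigma K_z\,dz$ differs from $T(1_\Sigma)$ by at most $C(m_0)|D|/\sqrt M$ in trace norm. Choose $m_0$ and then $M$ large, and let $D'$ be the cap with twice the radius of $D$. Then
\begin{equation}\label{linear}
\cN(T(1_\Sigma))\leq\tfrac14\delta|D|+C(\delta)W_{D'} .
\end{equation}

Write $\mathcal K=W-\mu\ell\hat N$, and let $\langle\cdot\rangle_t$ be the state defined by $P_{t\varphi}\Psi$, $0\leq t\leq1$. Conjugation by $P_{t\varphi}$ changes $W(z)$ by $O(\lambda e^{-\dist(z,D)})$ in norm. As $\Psi$ is a ground state,
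\[
\langle\mathcal K\rangle_t-\min\mathcal K=\langle\mathcal K-P_{t\varphi}\mathcal KP_{t\varphi}^{-1}\rangle_t\lesssim\lambda|D| .
\]
Apply to this state the loss channel with $J=1-T(1_{D'})$. It removes at most $2|D'|$ particles on average. By \eqref{gauss} it lowers $\langle W\rangle_t$ by $\langle W_{D'}\rangle_t+O(|D|^{1/2})$. The variational principle gives
\[
\langle W_{D'}\rangle_t\lesssim(\lambda+\mu+|D|^{-1/2})|D|\lesssim\lambda|D| .
\]
Together with \eqref{linear}, this yields
\[
\frac d{dt}\log\|P_{t\varphi}\Psi\|^2=\lambda\langle\cN(T(1_\Sigma))\rangle_t+O(\lambda^2|D|)\leq\lambda|D|\big(\tfrac14\delta+C(\delta)\lambda\big).
\]
Integrate over $t$ and take $\lambda$ small.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:meas}}

Normalize the Laplacian to have eigenvalues $-l(l+1)/(Q+1)$. Then
\begin{equation}\label{green}
\Delta\log|z-b|^2=\delta_b-(Q+1)^{-1}.
\end{equation}
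Constants $L\geq1$, $\delta$, $\lambda$, $M$ will be chosen in this order, depending on $\eta$.

\smallskip\noindent\emph{Step 1: the measurement.}
Give the real spherical harmonics of degrees $1\leq l\leq Q$ the norm
\[
\|f\|_*=L^{-1}\|\nabla(1-s\Delta)f\|_2,
\]
and let $(f_\alpha)$ be an orthonormal basis. For a general function $X$, $\|X\|_*$ denotes the norm of its projection onto this space. From the spectrum of $\Delta$ and rotation invariance,
\begin{equation}\label{CM}
\|\tau_f\|_2+\sqrt s\sum_i\|\tau_{\partial_if}\|_2\lesssim L\|f\|_*,\qquad\sum_\alpha\tau_{f_\alpha}(z)^2\lesssim\frac{L^2}s .
\end{equation}

We measure the observables $\cN_\alpha=\cN(T(f_\alpha))$ continuously for a unit time, as in \cite{BLP}. Explicitly, apply the Kraus operators
\[
(2\pi)^{-1/4}\exp\big(-\tfrac14(\xi-2\sqrt\tau\,\cN_\alpha)^2\big),\qquad\xi\in\mathbb R,
\]
for each $\alpha$ in turn, and repeat this $1/\tau$ times. Let $y(f_\alpha)$ be $\sqrt\tau/2$ times the sum of the outcomes for $\alpha$. Extend $y$ linearly by setting $y(1)=N-(Q+1)/\ell=(n+\ell-1)/\ell$, and $y=0$ on harmonics of degree $l>Q$.

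As $\tau\to0$, a Gaussian integration and the Lie product formula show that the Laplace transforms converge. The limit is a measure $\cI(dy)$, with values in the completely positive maps, such that
\[
\cI(e^{y(X)})=e^{\cL_X},\qquad\cL_X(O)=-\tfrac12\sum_\alpha[\cN_\alpha,[\cN_\alpha,O]]+\tfrac12\{\cN(T(X)),O\}+\tfrac18\|X\|_*^2\,O .
\]
In the same way all $e^{t\cL_X}$, $t\geq0$, preserve positivity. Put $F(\zeta)=\cI(\zeta)(1)$. For any operator $G>0$, the Kraus representation and the Cauchy--Schwarz inequality give
\begin{equation}\label{CS}
|\langle\Phi,F(\zeta)\Psi\rangle|^2\leq\big\langle\Phi,e^{\cL_X}(G^{-1})\Phi\big\rangle\,\big\langle\Psi,\cI(|\zeta|^2e^{-y(X)})(G)\Psi\big\rangle .
\end{equation}

Let $\beta$ be a smooth radial probability kernel of radius $\sqrt s$, and define $\vartheta(z)=y(\beta(\cdot,z))$. Then $y(\beta*X)=\int X\vartheta$ for every integrable $X$.

Since $\cL_X(1)\leq2\|X\|_1+\|X\|_*^2/8$, we have $\bE e^{y(X)}\leq\exp(2\|X\|_1+\|X\|_*^2/8)$. So the random variables $\vartheta(z)$ and $\nabla\vartheta(z)$ have $L^p$ norms $\lesssim1+\sqrt p/s$. Take $p=\log Q$. Sobolev's inequality on unit caps gives $\bE\|\vartheta\|_\infty^p\leq C^pQ$, and (a) follows.

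\smallskip\noindent\emph{Step 2: a rough bound.}
Consider admissible functions $g_t=g+tk$, where $k$ is smooth with $|\nabla k|\lesssim\sigma$. Write $A=A_{g_t}$ and $P=P_{g_t}$, and let $\cL_1=-\frac12\sum_\alpha[T(f_\alpha),[T(f_\alpha),\cdot\,]]$ act on one-body operators. We claim that
\begin{multline}\label{gen}
P^{-1}\big[(\cL_X-\partial_t)P^2\big]P^{-1}\\
=2\sum_\alpha\cN(v(f_\alpha))^2+\dG(r_1)+\cN(r_2)+\cN\big(\re A^{-1}T(X-k)A\big)+\tfrac18\|X\|_*^2,
\end{multline}
where
\begin{gather*}
v(f)=\im A^{-1}[T(f),A],\qquad r_2=\re A^{-1}\big(T(k)A-T(ke^{g_t/2})\big),\\
r_1=2\re A^{-1}\cL_1(A)-\sum_\alpha\big(A^{-1}[T(f_\alpha),A]^2A^{-1}+2v(f_\alpha)^2\big).
\end{gather*}
To check this, write $P^{-1}\cN_\alpha P=Z=Z_1+iZ_2$ with $Z_1,Z_2$ Hermitian. Then $Z_2=\cN(v(f_\alpha))$. The double commutator contributes
\[
ZZ^*-\tfrac12Z^2-\tfrac12Z^{*2}=2Z_2^2+i[Z_2,Z_1].
\]
The last term is a one-body operator. The same identity for one particle shows that its sum over $\alpha$ is $\dG(A^{-1}\cL_1(A^2)A^{-1}-2\sum v(f_\alpha)^2)$, which equals $\dG(r_1)$. The remaining terms of \eqref{gen} come from the anticommutator and from $P^{-1}\partial_tP=\cN(A^{-1}\partial_tA)$.

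By (K2), $v(f)\prec\bar\sigma\tau_f$ and $r_2\prec\bar\sigma^2$. By (K2) and \eqref{CM}, $O\prec\sigma'$ implies $\cL_1(O)\prec L^2\sigma'/s$.

We need a better bound on $\cL_1(A)$. Let $k_t$ be the smooth part of $g_t$. To estimate the kernel at $(z,\cdot)$, subtract from $e^{g_t/2}$ the affine function of the Cartesian coordinates that is tangent to $e^{k_t/2}$ at $z$. At $z'$ the remainder is
\[
\lesssim e^{k_t(z)/2}\big(\sigma^2+\sigma Q^{-1/2}+\lambda e^{-\dist(\cdot,D)}\big)(z)\;e^{C|z-z'|}.
\]
The Toeplitz operator of the affine function is a combination of $1$ and the $D_i$. We have $\cL_1(1)=0$. By Schur's lemma $\cL_1(D_i)=-bD_i$, with
\[
b=\frac{\sum_\alpha\|[T(f_\alpha),D_i]\|_{\rm HS}^2}{2\|D_i\|_{\rm HS}^2}\lesssim\frac{L^2}{sQ}.
\]
Since $D_i\prec\sqrt Q$, the affine part obeys the same bound as the term with $\sigma Q^{-1/2}$. Altogether
\begin{equation}\label{drift}
\|r_1\|_1\lesssim\frac{L^2}s\,(\cE+\lambda|D|)\lesssim L^2\cE .
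\end{equation}
By (K4) and \eqref{pauli}, the right side of \eqref{gen} is at most $CL^2\cE+C\|X-k\|_1+\|X\|_*^2$. Duhamel's formula and positivity then give, for $0\leq t\leq1$,
\begin{equation}\label{rough}
e^{t\cL_X}(P_g^2)\leq\exp\big(CL^2\cE+C\|X-k\|_1+\|X\|_*^2\big)\,P_{g+tk}^2 .
\end{equation}

\smallskip\noindent\emph{Step 3: a fine bound.}
Now take $g_t=th$, with $h$ from \eqref{h}, and
\[
w=w_a+w_b\asymp(s+d^2)^{-1},\qquad X=\beta*(\gamma+\Lambda w).
\]
Then $e^{-y(X)}=\omega_{ab}$. The bound \eqref{rough} would lose a large power of $Q$. We improve it by expressing \eqref{gen} through the excess densities of the cells, $q_I=\cN(T(1_I))/|I|$. Put $d_I=\min_Id$, and let $w_I$ be the mean of $w$ over $I$. In this step the terms $o(\log Q)$ may depend on $L,\Lambda,M$, but the constants $C$ do not.

First, $\|X\|_*^2\leq CL^{-2}\log Q+o(\log Q)$. By \eqref{drift} with $\lambda=0$, $\|r_1\|_1=o(\log Q)$.

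Second, the Leibniz rule and (K2) give
\[
[D_i,v(f)]\prec\big(d^{-1}s^{-1/2}+d^{-2}\big)\Big(\tau_f+\sqrt s\sum_j\tau_{\partial_jf}\Big).
\]
Let $v_I(f)$ be the mean over $I$ of $v(f)(z,z)$. By (K3), the difference $v(f)-\sum_Iv_I(f)T(1_I)$ obeys the same bound, with a constant depending on $M$. By (K4) and \eqref{CM} it contributes $o(\log Q)$. For the main part, $\sum_I|I|d_I^2|v_I(f)|^2\lesssim\|\tau_f\|_2^2\lesssim L^2\|f\|_*^2$. The argument for (K4) therefore gives
\[
\sum_\alpha\cN(v(f_\alpha))^2\leq CL^2\sum_I|I|d_I^{-2}q_I^2+o(\log Q).
\]

Third, $X-h=\Lambda\beta*w-h_1+(\beta-\beta_0)*\gamma$. The last function is supported in $d\lesssim\sqrt s$, has $L^1$ norm $O(s)$, and has gradient $O(1/d)$. By (K2), the conjugation by $A$ in \eqref{gen} can be dropped at a cost $o(\log Q)$. The operator $r_3=r_2-T(h_1)$ satisfies $r_3\prec d^{-2}$ and $[D_i,r_3]\prec d^{-3}$. By (K3),
\[
\cN(r_2)+\cN\big(\re A^{-1}T(X-h)A\big)=\sum_I|I|(o_I+\Lambda w_I)q_I+o(\log Q),\qquad|o_I|\leq Cd_I^{-2}.
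\]

The cells with $d_I^2\leq s$ contribute $o(\log Q)$ to these sums. For the others, $d_I^{-2}\lesssim w_I$.

Let $\bT$ compress a function of the $N$ positions to $\bigwedge^NV_Q$. Let $n_I$ be the number of positions in $I$, and $x_I=n_I/|I|-1/\ell$. Then $q_I=\bT(x_I)$ and $q_I^2\leq\bT(x_I^2)$. So \eqref{gen} is at most
\[
\bT\Big(\sum_I|I|w_I\big(C_1L^2(|x_I|+x_I^2)+\Lambda x_I\big)\Big)+CL^{-2}\log Q+o(\log Q).
\]
We choose $\Lambda=4C_1L^2$. \emph{With this choice, cells of low density do not contribute.} Indeed, since $x_I\geq-1$,
\[
C_1L^2(|x_I|+x_I^2)+\Lambda x_I\leq CL^2\big(\min((x_I)_+,3)+e^{n_I-5|I|/2}\big).
\]
By \eqref{pauli}, $\bT(e^{n_I})=\Gamma(1+(e-1)T(1_I))\leq e^{(e-1)|I|}$. So the exponential terms contribute at most $CL^2e^{-M/2}\log Q$.

For the other terms, use $w_I\lesssim\sum_{D\supset I}|D|^{-1}$. Here $D$ runs over $O(\log Q)$ caps of dyadic areas centered at $a$ or $b$. The caps with $|D|<Q^\delta$ contribute at most $CL^2\delta\log Q$. For each of the others,
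\[
\frac1{|D|}\sum_{I\subset D}|I|\min((x_I)_+,3)\leq\delta+3\sum_{\Sigma\subset D}\exp\Big(\lambda\sum_{I\subset\Sigma}|I|x_I-\lambda\delta|D|\Big),
\]
where $\Sigma$ runs over the at most $2^{|D|/M}$ unions of cells. (Consider the union of the cells with $x_I>0$.) With $\varphi=\lambda1_\Sigma$, (K2) and \eqref{pauli} give
\[
\bT\Big(\exp\lambda\sum_{I\subset\Sigma}|I|x_I\Big)=e^{-\lambda|\Sigma|/\ell}\,\Gamma(T(e^\varphi))\leq e^{C\lambda^2|D|}P_\varphi^2 .
\]
Choose $L$ large, then $\delta$ small, and take $M$ large. For large $Q$ the right side of \eqref{gen} is then at most
\[
\eta\log Q+CL^2\sum_{D,\Sigma}e^{(C\lambda^2-\lambda\delta)|D|}P_\varphi^2,
\]
where only caps with $|D|\geq Q^\delta$ occur. Apply Duhamel's formula to $Q^{\eta t}P_{th}^2$, and estimate the source term by \eqref{compose} and \eqref{rough}. We obtain
\begin{equation}\label{fine}
e^{\cL_X}(1)\leq Q^\eta P_h^2+Q^{C(L)}\sum_{D,\Sigma}e^{(CL^2\lambda^2-\lambda\delta)|D|}P_{h+\varphi}^2 .
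\end{equation}

\smallskip\noindent\emph{Step 4: proof of (b).}
Put $\chi=F(\zeta)\Psi$ and $Z=\sup|\zeta|^2\omega_{ab}$. Write $\preceq$ for inequalities up to a factor $Q^{C(L)}e^{CL^2\lambda^2|D|}$. By \eqref{compose} and \eqref{rough},
\[
e^{\cL_X}(P_\varphi^{-2})\preceq P_{h-\varphi}^2,\qquad e^{\cL_0}(P_\varphi^2)\preceq P_\varphi^2 .
\]
Use \eqref{CS} with $G=P_\varphi^2$, together with Lemma~\ref{lem:dense}. This gives
\[
\|P_{h-\varphi}^{-1}\chi\|^2\preceq Z\|P_\varphi\Psi\|^2\leq Ze^{\lambda\delta|D|/2}.
\]
By \eqref{compose}, the vector $\Phi=P_h^{-2}\chi$ satisfies $\|P_{h+\varphi}\Phi\|^2\preceq\|P_{h-\varphi}^{-1}\chi\|^2$. The expectation in $\Phi$ of the last term in \eqref{fine} is therefore at most
\[
Z\,Q^{C(L)}\sum_D\exp\big((M^{-1}+CL^2\lambda^2-\tfrac12\lambda\delta)|D|\big).
\]
For $\lambda$ small and $M$ large this is $Q^{-\infty}Z$, because $|D|\geq Q^\delta$.

Let $m=\|P_h^{-1}\chi\|^2=\langle\Phi,\chi\rangle$. Now \eqref{CS} with $G=1$ reads
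\[
m^2\leq(Q^\eta m+Q^{-\infty}Z)\,\bE[|\zeta|^2\omega_{ab}].
\]
Since $\bE[|\zeta|^2\omega_{ab}]\leq Z$, this implies (b).

\smallskip\noindent\emph{Step 5: proof of (c).}
Take $k=X=K\beta*\psi_a$ with $K=(\log Q)^{1/4}$. This function is supported in $|z-a|^2\leq m_1/25$, and $|\nabla k|^2+|\nabla^2k|\lesssim K^2/s\to0$. It is thus admissible, with $\cE+\|X\|_*^2\lesssim K^2m_1/s=o(Km_1)$. On the support of $\zeta$ we have $y(X)\geq-K$. So \eqref{CS} and \eqref{rough} give
\[
\|P_k^{-1}F(\zeta)\Psi\|\leq e^{o(Km_1)}.
\]

On the other hand, $\Omega_a=\Gamma(p)$, where $p$ projects onto the orbitals $e_m(a)$ with $m\geq m_1$. By \eqref{gauss}, $\|p(A_k-1)\|_1\leq e^{CK\log m_1-cm_1}\leq1$. Hence $\|\Gamma(pA_k)\|\leq e$ by \eqref{pauli}. Jensen's inequality gives $\log\det A_k\geq\frac12\int k\geq cKm_1$. So $\|\Omega_aP_k\|\lesssim e^{-cKm_1}$. As $Km_1\geq(\log Q)^{21/20}$, this proves (c).\qed

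\subsection{Proof of Lemma~\ref{lem:berg}}

For $f\in V_{n-1}$ write $p=|f|^2e^u$, and give $V_{n-1}$ the norm $(\int p)^{1/2}$. Let $B$ be the sum of the functions $p$ over an orthonormal basis. Then $\int B=n$, and $p\leq B$ for every unit vector. Let $f_a$ be the normalized reproducing kernel at $a$, so that $p_a(a)=B(a)$.

By \eqref{green}, for $f\neq0$,
\begin{equation}\label{subh}
\Delta\log p=\sum_{f(z)=0}\delta_z-\ell\vartheta+\frac\ell{Q+1}\ \geq\ -\ell\vartheta .
\end{equation}
The inequality is preserved under sums of the functions $p$, so it holds for $B$ as well. Since $\vartheta$ is bounded, on any cap of radius $2$ the function $p$ is comparable to the squared modulus of a holomorphic function. Hence $B\lesssim1$ and $\sup_{B(a,1)}B\lesssim\int_{B(a,2)}B$.

Again by \eqref{green}, $\Delta\psi_a=\mathfrak m_a-\delta_a$, where $\mathfrak m_a$ is a radial probability measure. Set $\nu(a)=B(a)$ if $8B(a)$ is at least as large as each of the three averages
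\[
\frac n{Q+1},\qquad\int B\,d\mathfrak m_a,\qquad\frac1{|B(a,2)|}\int_{B(a,2)}B,
\]
and $\nu(a)=0$ otherwise. Each average has integral $n$ over $a$, so $\int\nu\geq5n/8$.

Let $\nu(a)>0$. By \eqref{subh} and Jensen's inequality,
\[
\ell\int\psi_a\vartheta\geq\log B(a)-\log\int B\,d\mathfrak m_a\geq-\log8 ,
\]
so $\int\psi_a\vartheta\geq-1$. Also $\sup_{B(a,1)}p_a\lesssim p_a(a)$. Cauchy's estimate then provides $r_0$ such that $p_a(a')\asymp\nu(a)\gtrsim1/Q$ for $|a'-a|=r_0$.

A direct computation shows that $\Delta w_b$ is negative on a cap contained in $|z-b|^2\leq s$ and positive elsewhere. Its two parts have the same mass $\mathsf m\lesssim1/s$. We test \eqref{subh} for $p_a$ against $w_b$. On the positive part we use $\log p_a\leq C$. On the negative part we use that, by \eqref{subh}, radial averages of $\log p_a$ over this cap are at least $\log p_a(b)-Cs$. The result is
\[
-\ell\int w_b\vartheta\leq C-\mathsf m\log p_a(b).
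\]
With $\eta'=\Lambda\mathsf m/\ell=o(1)$, apply this at $b$ and at $a'$:
\[
G(b)=\nu(a)\frac{p_a(b)}{p_a(a')}\,e^{-\Lambda\int(w_{a'}+w_b)\vartheta}\leq C(\Lambda)\,Q^{\eta'}p_a(b)^{1-\eta'} .
\]
Since $p_a\lesssim1$ and $\int p_a^{1-\eta'}\leq(Q+1)^{\eta'}$, the lemma follows.\qed

\section{Proofs of the theorems and corollaries}\label{app:B}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We may assume $\kappa\leq1$. We copy small pieces of the given state onto a sphere with flux $Q_0\leq|D|$ and apply Proposition~\ref{pro} there.

Fix a small $\beta=\beta(\ell)>0$. Divide the small sphere into cells $I$ of area $\asymp Q_0^\beta$, with diameter and perimeter $\lesssim Q_0^{\beta/2}$. For each cell, independently, choose a uniform point of $D$ and a uniform orientation. Identify the cell with a neighborhood of that point, using equal-area polar coordinates and the symmetric gauge on both spheres.

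Let $J_I:V_{Q_0}\to V_Q$ restrict a function to $I$, transplant it isometrically, and project onto $V_Q$. Then $J=\bigoplus_IJ_I$ is a contraction. Apply its loss channel to independent copies of the given state, and average over the random choices. This defines a state $\langle\cdot\rangle_0$ on the Fock space of $V_{Q_0}$.

In these coordinates the orbitals $e_m(z)$, $m<\ell$, of either sphere agree on the cell with the planar ones up to $O(Q_0^{C\beta-1})$. Let $z\in I$ be at distance at least $\log Q_0$ from $\partial I$. By \eqref{gauss}, $Je_m(z)$ is then the orbital at the image point in the copy $I$, up to a phase and an error $O(Q_0^{-\beta})$. The law of the image point is within $O(Q_0^{\beta/2}|D|^{-1/2})$ of the uniform law on $D$ in total variation. The remaining points $z$ cover a fraction $O(Q_0^{-\beta/2}\log Q_0)$ of the sphere. As $N_0(z)$ and $W(z)$ are bounded,
\[
\frac{\langle\hat N\rangle_0}{Q_0+1}=\frac1\ell+\eps+O(Q_0^{-\beta/3}),\qquad\frac{\langle W\rangle_0}{Q_0+1}=\frac{\langle W_D\rangle}{|D|}+O(Q_0^{-\beta/3}).
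\]

Take $Q_0=\lceil(C_*/\eps)^{6/\beta}\rceil$. Proposition~\ref{pro}, with exponent $\kappa\beta/6$, gives
\[
\frac{\langle W_D\rangle}{|D|}\geq c\,\eps\,(\eps/C_*)^\kappa-C(\eps/C_*)^2 .
\]
For $C_*$ large this is at least $c'\eps^{1+\kappa}$. Finally $\eps\leq1-1/\ell$, so the hypothesis $|D|\geq\eps^{-1/\alpha}$ ensures $|D|\geq Q_0$ if $\alpha$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $D=\bS$ we have $\eps=(n+\ell-1)/(\ell(Q+1))\asymp n/Q$. If $\eps\geq(Q+1)^{-\alpha}$, the lower bound is Theorem~\ref{thm:local}. Otherwise $Q^{-\alpha\kappa}\geq\eps^\kappa$, and it follows from Proposition~\ref{pro} with exponent $\alpha\kappa$.

For the upper bound, start from a zero mode with $N_*=\lfloor Q/\ell\rfloor+1$ particles and add particles uniformly, as in \cite{LY}. That is, replace an $N'$-particle density matrix $\varpi$ by
\[
\frac1{Q+1-N'}\int c_0(z)^*\varpi\,c_0(z)\,dz .
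\]
Since $\|[W,c_0(z)^*]\|\lesssim1$, each step costs a bounded energy as long as $N'\leq Q/2$. We need $N-N_*\leq2n$ steps. If $N>Q/2+1$, then $n\geq Q/2$, and the bound $W\lesssim Q$ suffices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mu}]
Comparison with $N_*$ shows that $N\geq N_*$. If $N>N_*$, then $n\geq1$ and $E(N,Q)\leq\mu(N-N_*)\leq2\mu n$. Theorem~\ref{thm:main} with $\kappa=1/k$ gives $n/Q\leq C_k\mu^k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pot}]
Let $\bar\rho$ be the average of $\rho$ over caps of area $\sqrt Q$, and put $\eps(z)=(\bar\rho(z)-1/\ell)_+$. Averaging Theorem~\ref{thm:local} over these caps gives $\langle H\rangle\geq c\int\eps^{1+\kappa}-o(Q)$. By continuity, $\int V\rho=\int V\bar\rho+o(Q)$. Moving the excess mass $\int\eps$ to places where $\bar\rho<1/\ell$ produces a density that is allowed in the bathtub problem. Hence $\int V\bar\rho\geq E^{\rm bt}_V-v\int\eps$. It remains to use $c\eps^{1+\kappa}-v\eps\geq-Cv^{1+1/\kappa}$ with $\kappa=1/(k-1)$.
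\end{proof}

\end{document}
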